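\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bpartial}{\bar{\partial}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{On the $p$-essential normality of principal submodules on pseudoconvex domains of finite type and the termination of Kohn's algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
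\maketitle

\begin{abstract}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite type. We prove that every submodule of the Bergman module generated by a function holomorphic near $\overline\Omega$ is $p$-essentially normal for all $p$ above a finite number depending only on $\Omega$. Douglas, Guo and Wang had treated strongly pseudoconvex domains. Our proof follows Kohn's algorithm of multiplier ideals, and for this purpose we prove Kohn's conjecture: the algorithm terminates at every point of finite type of a $C^\infty$ pseudoconvex boundary. We also obtain the $p$-essential normality of the submodule and the quotient module defined by an arbitrary complex hypersurface near $\overline\Omega$.
\end{abstract}

\section{Introduction}

A commuting tuple $(T_1,\ldots,T_n)$ of bounded operators turns a Hilbert space into a \emph{Hilbert module} over $\C[z_1,\ldots,z_n]$. Restricting the tuple to a closed invariant subspace gives a \emph{submodule}, and compressing it to the orthogonal complement gives the corresponding \emph{quotient module}. A module is \emph{essentially normal} when all the commutators $[T_i,T_j^*]$ are compact, and \emph{$p$-essentially normal} when they lie in the Schatten class $\mathcal S^p$.

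The basic example is the Bergman module $L_a^2(\Omega)$ of a bounded domain, on which the coordinates act by multiplication. It is essentially normal on every smoothly bounded pseudoconvex domain of finite type, because the $\bpartial$-Neumann operator is compact there \cite{Cat84,Str}. The problem raised by Arveson \cite{Arv} and Douglas \cite{Dou} is whether such a property passes to the submodules and quotient modules defined by analytic equations. When it does, the equations determine a $K$-homology class on the boundary.

On the ball, Douglas and K.~Wang \cite{DW} settled the case of one polynomial equation. The homogeneous conjecture was recently proved by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}, and the latter authors went on to treat all polynomial submodules on the ball \cite{DFT2}. On strongly pseudoconvex domains, Douglas, Guo and Y.~Wang \cite{DGW} proved $p$-essential normality, $p>n$, for the submodule
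\[
[h]=\overline{hL_a^2(\Omega)}
\]
generated by a function $h$ holomorphic near $\overline\Omega$. All these results concern boundaries with a nondegenerate Levi form. Our main result removes that restriction.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain of finite type. There is $p_0=p_0(\Omega)<\infty$ such that, for every $h$ holomorphic near $\overline\Omega$, the modules $[h]$ and $[h]^\perp$ are $p$-essentially normal for all $p>p_0$.
\end{thm}

The proof in \cite{DGW} combines a sub-mean inequality with sharp estimates of reproducing kernels. Such estimates are not available at finite type. Indeed, bounded solutions of the $\bpartial$-equation \cite{Du} and peak functions \cite{Peak} may fail to exist, even for real-analytic boundaries. We keep a version of the sub-mean inequality and replace the kernels by an observation about a defining function $\rho$. On holomorphic functions, the operator $\partial_j\partial_n^{-1}$ agrees to leading order with multiplication by $\rho_{z_j}/\rho_{z_n}$, and this remains true with the weight $|h|^2$. It therefore suffices to approximate $\bar z_i$ on the boundary by functions which are holomorphic, to high order, in $z$ and these ratios.

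The approximation is built by an induction whose steps are exactly those of Kohn's algorithm for subelliptic multipliers \cite{Kohn}, so we need that algorithm to terminate. Kohn proved termination for real-analytic boundaries, using a theorem of Diederich and Forn\ae ss \cite{DF}. The corresponding statement for $C^\infty$ boundaries of finite type is known as Kohn's conjecture. Catlin \cite{Cat87} obtained subelliptic estimates by a different method; see \cite{Siu,Nic,Zai} for later work on the algorithm and the related geometry. We know of no earlier complete proof of the conjecture, and we give one here.

\begin{thm}[Theorem \ref{thm:kohn}]\label{thm:B}
Let $\zeta$ be a point of finite D'Angelo $q$-type on a $C^\infty$ pseudoconvex hypersurface in $\C^n$, where $1\le q\le n-1$. Then Kohn's algorithm for $(0,q)$-forms at $\zeta$ reaches the unit ideal in finitely many steps.
\end{thm}

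Together with \cite{Kohn}, this also gives a new proof that finite type implies a subelliptic estimate. The difficulty in the smooth category is that the zero set of an ideal says too little about the ideal. We work instead at a generic point of the ideal, with coordinates in a real closed field.

For an analytic set $V$, let $\PP_V$ consist of the functions in $L^2_a(\Omega)$ vanishing on $V\cap\Omega$. Our method also yields the following, which was proved for the ball in \cite{DGW}.

\begin{thm}[Theorem \ref{thm:geom}]
Let $\Omega$ and $p_0$ be as in Theorem \ref{thm:A}. If $V$ has pure codimension one in a neighborhood of $\overline\Omega$, then $\PP_V$ and $\PP_V^\perp$ are $p$-essentially normal for all $p>p_0$. Moreover, $[h]=L^2_a(\Omega)\cap h\Hol(\Omega)$ for every $h$ holomorphic near $\overline\Omega$.
\end{thm}

Section 2 contains definitions and quoted results. Theorem \ref{thm:B} is proved in Section 3. Section 4 converts it into an approximation theorem, and Section 5 converts that into an inequality for Bergman functions. The statements about modules are deduced in Sections 6 and 7.

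\section{Preliminaries}

Throughout, $S$ is a $C^\infty$ pseudoconvex hypersurface, and $S=\partial\Omega$ when a domain is given. Near a point $\zeta\in S$ we choose unitary coordinates $z=(z',z_n)$ and a defining function of the form
\begin{equation}\label{eq:chart}
\rho=\re z_n-\phi(z',\im z_n).
\end{equation}
Write $\rho_j=\partial_j\rho=\partial\rho/\partial z_j$, and for $1\le i,j\le n-1$ set
\[
\beta_j=\rho_j/\rho_n,\qquad L_j=\partial_j-\beta_j\partial_n,\qquad \lambda_{ij}=\partial\bpartial\rho(L_i,\bar L_j).
\]

\begin{defn}[\cite{DA}]
A smooth real germ $r$ at $0\in\C^l$ has \emph{finite type} if $\operatorname{ord}(r\circ\gamma)/\operatorname{ord}\gamma$ is bounded over all nonconstant holomorphic curves with $\gamma(0)=0$. The point $\zeta$ has \emph{finite $q$-type} if $z\mapsto\rho(\zeta+\iota z)$ has finite type for some linear embedding $\iota:\C^{n-q+1}\to\C^n$. A domain has \emph{finite type} if all its boundary points have finite $1$-type.
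\end{defn}

\begin{defn}[\cite{Kohn}]\label{def:kohn}
Consider ideals of germs at $\zeta$ of smooth complex functions on $S$. The \emph{real radical} of an ideal consists of all $g$ such that $|g|^m\le|f|$ for some $m\ge 1$ and some $f$ in the ideal. Put $I_0^q(\zeta)=0$. Let $I^q_{k+1}(\zeta)$ be the real radical of the ideal generated by $I_k^q(\zeta)$ and the minors of order $n-q$ of all matrices whose rows are taken from
\begin{equation}\label{eq:rows}
(\lambda_{1j},\ldots,\lambda_{n-1,j}),\quad j<n,\qquad\text{and}\qquad (L_1g,\ldots,L_{n-1}g),\quad g\in I_k^q(\zeta).
\end{equation}
\end{defn}

Kohn's ideals of germs on $\C^n$ contain $\rho$, and they are the inverse images of these ideals under restriction to $S$.

\medskip
\noindent{\bf Notations:}
\begin{enumerate}
\item $\delta(z)=\dist(z,\partial\Omega)$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$.
\item We parametrize $S$ by $(z',\im z_n)\in\R^{2n-1}$. Balls $B(x,r)\subset S$ and the measure $dx$ refer to these parameters. The standard basis vectors are $e_j$.
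\item $\LL r(y;\xi)=\sum r_{j\bar k}(y)\xi_j\bar\xi_k$ is the complex Hessian of $r$.
\item $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$.
\end{enumerate}

We use three groups of known results. The first comes from real algebra.

\begin{lem}[\cite{BCR}, \cite{EP}]\label{lem:real}
\begin{enumerate}
\item A first-order statement about ordered fields, with real parameters, which is true in $\R$ is true in every real closed field containing $\R$ (the Tarski--Seidenberg principle).
\item A closed semialgebraic set is a finite union of sets $\{Q_1\ge0,\ldots,Q_l\ge0\}$ with polynomials $Q_j$.
\item A convex subring of a real closed field is a valuation ring. Its residue field is real closed, and the residue map preserves weak inequalities.
\end{enumerate}
\end{lem}

A real submanifold $O\subset\C^m$ through $0$ is \emph{generic} if $T_0O$ spans $\C^m$ over $\C$. It satisfies the \emph{bracket condition of order $k$} if the brackets of length at most $k$ of its complex tangential vector fields span $T_0O$.

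\begin{lem}[Bloom--Graham, Tumanov; see {\cite[Chapters IV and VIII]{BER}}]\label{lem:CR}
Let $O$ be real-analytic, generic and of positive codimension, and let it satisfy the bracket condition of order $k$.
\begin{enumerate}
\item After a holomorphic polynomial change of coordinates of degree at most $k$, the coordinates $v_j$ can be given integer weights $1\le m_j\le k$ so that $O$ is a graph
\[
\im v_j=P_j+(\text{terms of weight}>m_j),\qquad l<j\le m,
\]
over the variables $v_1,\ldots,v_l,\re v_{l+1},\ldots,\re v_m$. Here $P_j$ is a real polynomial, homogeneous of weight $m_j$. The model $O_0=\{\im v_j=P_j,\ j>l\}$ satisfies the same bracket condition.
\item The analytic discs of class $C^1$ up to the boundary, with boundary in $O$, cover a set with nonempty interior.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:dbar}
Let $\Omega$ be bounded and pseudoconvex.
\begin{enumerate}
\item \cite{Hor} There is a bounded linear operator $\Theta$ from the $\bpartial$-closed $(0,1)$-forms with $L^2$ coefficients to $L^2(\Omega)$ such that $\bpartial\Theta\omega=\omega$.
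\item \cite{Cat84,Sib} If $\Omega$ is smoothly bounded and of finite type, then $\overline\Omega$ has a basis of Stein neighborhoods.
\end{enumerate}
\end{lem}

\section{Kohn's Algorithm}

This section is devoted to the following theorem.

\begin{thm}\label{thm:kohn}
If $\zeta\in S$ has finite $q$-type, then $1\in I_k^q(\zeta)$ for some $k$.
\end{thm}

Here is the plan. If the algorithm does not terminate, we take a minimal prime over the union of its ideals and expand $\rho$ at the generic point of this prime. This gives a formal pseudoconvex hypersurface over a real closed field. Its Levi null directions generate a formal CR manifold, whose complexification must lie in the hypersurface. That contradicts the stability of finite type.

The passage from null directions to a complex manifold is the idea of Diederich and Forn\ae ss \cite{DF}. Zaitsev \cite{Zai} gave a version for formal series with real coefficients. The first lemma is a form of D'Angelo's openness theorem \cite{DA}.

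\begin{lem}\label{lem:open}
Let $r$ be a germ of finite type on $\C^l$. There are $k$ and $\epsilon>0$ with the following property. If the coefficients of degree at most $2k$ of a real formal series $r'$ are within $\epsilon$ of those of $r$, and $\gamma$ is a formal holomorphic curve with $\gamma(0)=0$ and $\gamma'(0)\ne0$, then $r'\circ\gamma$ has a nonzero term of degree less than $2k$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $r_\nu,\gamma_\nu$ with $k=\nu$ and $\epsilon=1/\nu$. Let $\mathcal O=\C[[z]]$, with maximal ideal $\mathfrak n$, and put
\[
J_{\nu,k}=\{f\in\mathcal O: f\circ\gamma_\nu=O(t^k)\}.
\]
This ideal has codimension $k$ and contains $\mathfrak n^k$. For $k\le\nu$, the image of $r_\nu$ in
\[
(\mathcal O/J_{\nu,k})\otimes\overline{(\mathcal O/J_{\nu,k})}\cong\C[t,\bar t]/(t^k,\bar t^k)
\]
is zero. Along a diagonal subsequence, $J_{\nu,k}$ converges to some $J_k$ in the Grassmannian of $\mathcal O/\mathfrak n^k$, for every $k$. The $J_k$ form a decreasing sequence of ideals of codimension $k$, and the Taylor series of $r$ lies in the ideal generated by $J_k$ and $\bar J_k$.

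The ideal $J=\bigcap J_k$ has infinite codimension. Normalizing a one-dimensional quotient domain of $\mathcal O/J$, we find a nonzero formal curve $\gamma$ on which $J$ vanishes. By Chevalley's lemma on complete local rings, for each $m$ there is $k$ with $J_k\subset J+\mathfrak n^m$. Hence $r\circ\gamma=0$ formally. The truncations of $\gamma$ contradict finite type.
\end{proof}

Let $K\supset\R$ be a real closed field, so that $K(i)$ plays the role of $\C$. Let $r$ be a formal series over $K$ in the real coordinates of $K(i)^n$, with $r(0)=0$ and $dr(0)\ne0$. We call $r$ \emph{pseudoconvex} if, whenever $y,\xi\in K(i)[[t]]^n$ satisfy
\[
y(0)=0,\qquad r(y)=0,\qquad \sum r_j(y)\xi_j=0,
\]
the series $\LL r(y;\xi)\in K[[t]]$ is zero or has positive lowest coefficient. Here $t$ is a real variable. This notion is invariant under formal holomorphic changes of coordinates.

\begin{lem}\label{lem:DF}
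Let $r$ be pseudoconvex. Let $V$ be a formal complex submanifold, and $O$ a formal generic submanifold of $V$ satisfying a bracket condition. If all first derivatives of $r|_V$ vanish along $O$, then $r|_V=0$.
\end{lem}

\begin{proof}
We may assume that $O\neq V$ and that $V$ is a coordinate subspace $K(i)^m$. Since $dr(0)\ne0$, we have $m<n$. Lemma \ref{lem:CR}(1) involves only a bounded number of Taylor coefficients, so it applies to $O$ by Lemma \ref{lem:real}(1). Use its coordinates $v$ and its weights.

Suppose $u=r|_V\ne0$, and let $u_0$ be its part of lowest weight, say $D$. Taking lowest weights in the equations $du=0$ along $O$ shows that $du_0$ vanishes along $O_0$. Hence so does $u_0$.

We claim that $u_0$ is plurisubharmonic. Choose a further coordinate $w$ so that the linear part of $r$ is $\re w$, and set the remaining coordinates equal to zero. Then
\[
r_t(v,w)=t^{-D}r(t^{m_1}v_1,\ldots,t^{m_m}v_m,t^Dw)=\re w+u_0(v)+O(t)
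\]
is a power series in $t$ with polynomial coefficients. Given $v,\xi\in K(i)^m$, we can solve recursively for $w(t)\in K[[t]]$ and $\xi'(t)\in K(i)[[t]]$ so that $r_t=0$ and $\partial r_t(\xi,\xi'(t))=0$ at $(v,w(t))$. On the dilated point and vector, the Hessian of $r$ equals $t^D(\LL u_0(v;\xi)+O(t))$. Thus $\LL u_0(v;\xi)\ge0$.

It remains to show that a plurisubharmonic polynomial $u_0$ vanishing with its gradient on $O_0$ is zero. For bounded degrees and a fixed order of the bracket condition, this is a first-order statement, so we may take $K=\R$. On a disc attached to $O_0$, the function $u_0$ is subharmonic and vanishes with its gradient on the boundary. By the Hopf lemma it vanishes on the disc. Lemma \ref{lem:CR}(2) now gives $u_0=0$, a contradiction.
\end{proof}

Let $A$ be the ring of germs at $\zeta$ of smooth real functions on $S$. In the next two lemmas, $\pp$ is a prime ideal of $A$ satisfying
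\begin{equation}\label{eq:convex}
f\in\pp,\quad g\in A,\quad |g|^m\le C|f|\quad\Longrightarrow\quad g\in\pp.
\end{equation}

\begin{lem}\label{lem:point}
There are a real closed field $K\supset\R$ and an $\R$-algebra homomorphism $\ev:A\to K$ with kernel $\pp$ and with the following property. If $(f_1,\ldots,f_l)\in A^l$ takes its values in a closed semialgebraic set, then $(\ev f_1,\ldots,\ev f_l)$ belongs to the set defined over $K$ by the same formula.
\end{lem}

\begin{proof}
For $f\in\pp$ and $s\notin\pp$, let $E(f,s)=\{|f|<|s|\}$. By \eqref{eq:convex}, this set meets every neighborhood of $\zeta$. Also
\[
E(f_1,s_1)\cap E(f_2,s_2)\supset E(f_1^2s_2^2+f_2^2s_1^2,\ s_1^2s_2^2).
\]
So there is an ultrafilter on $S$ containing all these sets and all neighborhoods of $\zeta$. The corresponding ultrapower $\R^*$ of $\R$ is real closed, and every $f\in A$ has a class $f^*\in\R^*$. The set
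\[
\{a\in\R^*:\ |as^*|\le1\text{ for some }s\notin\pp\}
\]
is a convex subring containing every $f^*$. Its maximal ideal consists of the $a$ with $|a|<|s^*|$ for all $s\notin\pp$, and it contains $f^*$ exactly when $f\in\pp$. Let $K$ be the residue field and $\ev f$ the residue of $f^*$.

Write a closed semialgebraic set as in Lemma \ref{lem:real}(2). The ultrafilter selects one member of the union, and the residue map preserves its inequalities. By Lemma \ref{lem:real}(1), the choice of defining formula is immaterial.
\end{proof}

Let $\theta=i\partial\rho|_S$. This is a real form whose kernel $H$ is the complex tangent bundle, with complex structure $J$. For a suitable choice of sign, $\lambda(X,Y)=\pm\theta([X,JY])$ is the real Levi form on $H$. It is symmetric, $J$-invariant and positive semidefinite. Let $\mathcal N$ be the set of germs of sections $X$ of $H$ with $\lambda(X,X)\in\pp$. Let $\mathcal D$ be the Lie algebra of real vector fields on $S$ with $X\pp\subset\pp$.

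\begin{lem}\label{lem:lie}
Every $Y$ in the Lie algebra generated by $\mathcal N\cap\mathcal D$ satisfies $\theta(Y)\in\pp$.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality and \eqref{eq:convex}, a section $X$ of $H$ lies in $\mathcal N$ if and only if $\theta([X,Z])\in\pp$ for all sections $Z$ of $H$. In particular, $\mathcal N$ is a $J$-invariant $A$-module. The vector fields with coefficients in $\pp$ form a Lie ideal of $\mathcal D$. It suffices to show that $\mathcal N\cap\mathcal D$ is closed under brackets modulo this ideal.

Fix $T$ with $\theta(T)=1$. For $X,Y\in\mathcal N\cap\mathcal D$, write $[X,Y]=Y'+aT$ with $Y'$ a section of $H$. By polarization, $a$ is a difference of two nonnegative elements of $\pp$. A nonnegative smooth germ $f$ satisfies $|df|^2\le Cf$. Hence $a$ and all its first derivatives lie in $\pp$, and $Y'\in\mathcal D$.

For a section $Z$ of $H$, write $[Y,Z]=Z'+bT$ in the same way. Then $b\in\pp$, and
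\[
\theta([X,[Y,Z]])=\theta([X,Z'])+Xb+b\,\theta([X,T])\in\pp.
\]
The same holds with $X$ and $Y$ interchanged. By the Jacobi identity,
\[
\theta([Y',Z])-Za+a\,\theta([T,Z])=\theta([[X,Y],Z])\in\pp.
\]
Therefore $Y'\in\mathcal N$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:kohn}]
Suppose that $I=\bigcup_kI_k^q(\zeta)$ is proper. It equals its own real radical, so it is closed under conjugation. Let $\pp$ be a minimal prime over the radical ideal $I\cap A$. By minimality,
\begin{equation}\label{eq:minimal}
\text{for every $f\in\pp$ there is $s\in A\setminus\pp$ with $sf\in I$.}
\end{equation}
If $|g|^m\le C|f|$, then $|sg|^m\le C'|sf|$, so $sg\in I$ and $g\in\pp$. Thus \eqref{eq:convex} holds. Take $K$ and $\ev$ from Lemma \ref{lem:point}, and let $K_0\subset K$ be the fraction field of $\ev(A)$. We extend homomorphisms on $A$ to complex germs by linearity. For a smooth germ $F$ on $\C^n=\R^{2n}$, put
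\[
\widehat F(y)=\sum_\alpha\ev(\partial^\alpha F|_S)\,y^\alpha/\alpha!.
\]

\noindent\textbf{Step 1: $\widehat\rho$ is pseudoconvex.}
We have $\widehat\rho(0)=0$. By Lemma \ref{lem:point}, each coefficient of $\widehat\rho$ differs from the corresponding Taylor coefficient of $\rho$ at $\zeta$ by less than any positive real number. In particular, $d\widehat\rho(0)\ne0$.

Fix $N\ge2$. Since $S$ is pseudoconvex, the Taylor polynomial $P$ of $\rho$ of degree $N$, at any point of $S$ near $\zeta$, satisfies
\[
\LL P(y;\xi)\ge-C_N\Big(|P(y)||\xi|^2+|\xi|\Big|\sum P_j(y)\xi_j\Big|+|y|^{N-1}|\xi|^2\Big)
\]
for all $|y|\le c$ and all $\xi$. This is a closed semialgebraic condition on the coefficients of $P$. It therefore holds over $K$ for the truncation of $\widehat\rho$. Insert the truncations of $y(t)$ and $\xi(t)$ from the definition of pseudoconvexity. The right side is then $O(t^{N-1})$ for small positive $t\in K$. Since $N$ is arbitrary, the claim follows.

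\medskip
\noindent\textbf{Step 2: null vector fields.}
For $f$ and $s$ as in \eqref{eq:minimal}, we have $\ev(L_j(sf))=\ev(s)\ev(L_jf)$. Hence, by Definition \ref{def:kohn}, the images under $\ev$ of the Levi rows and of all rows $(L_jf)_j$, $f\in\pp$, span a space of dimension less than $n-q$ over $K_0(i)$. Their common kernel has dimension at least $q$.

Clearing denominators, we obtain $q$ smooth combinations of the $L_j$ which are independent after applying $\ev$, and whose real and imaginary parts lie in $\mathcal N\cap\mathcal D$. Let $\mathfrak g\subset\mathcal D$ be the real Lie algebra generated by these parts.

\medskip
\noindent\textbf{Step 3: the formal orbit.}
Choose $X_1,\ldots,X_d\in\mathfrak g$ whose images under $\ev$ form a basis of the $K_0$-span of $\ev(\mathfrak g)$. Put $\Xi=\sum t_jX_j$ and define a homomorphism
\[
\sigma:A\to K[[t_1,\ldots,t_d]],\qquad \sigma(f)=\sum_k\ev(\Xi^kf)/k!.
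\]
It annihilates $\pp$, because $X_j\in\mathcal D$. It sends every other element of $A$ to a unit. Let $\Gamma=\sigma(z)-\ev(z)$, where $z$ is the vector of coordinate functions. This is a formal immersion; call its image $O$. By the chain rule, $\sigma(F|_S)=\widehat F\circ\Gamma$.

Every $Y\in\mathfrak g$ satisfies $sY\equiv\sum c_jX_j$ modulo $\pp$, with $c_j\in A$ and $s\notin\pp$. So $\sigma\circ Y$ is a $K[[t]]$-linear combination of the $\sigma\circ X_j$. The identity
\[
\partial_{t_i}e^{\Xi}=e^{\Xi}\sum_{k\ge0}\frac{(-\operatorname{ad}\Xi)^kX_i}{(k+1)!}
\]
now gives $\partial_{t_i}\circ\sigma=\sum_jm_{ij}(t)\,\sigma\circ X_j$, where $(m_{ij}(0))$ is the identity matrix. Inverting this matrix, we see that the formal vector fields $\widehat Y$, $Y\in\mathfrak g$, are tangent to $O$ and span its tangent bundle.

Each minor of the matrix $(\sigma(X_jz_k))$ is zero or a unit. Therefore the complex Jacobian matrix of $\Gamma$ has constant rank $m$, and $m\ge q$ by Step 2. By the formal rank theorem, $O$ is a generic submanifold of a formal complex submanifold $V$ of dimension $m$. The generators of $\mathfrak g$ are complex tangential to $O$, so $O$ satisfies a bracket condition.

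By Lemma \ref{lem:lie}, $\partial\widehat\rho$ annihilates the tangent bundle of $O$. It thus annihilates its complex span, which is the tangent bundle of $V$ along $O$. Lemma \ref{lem:DF} gives $\widehat\rho|_V=0$.

\medskip
\noindent\textbf{Step 4: the contradiction.}
Choose $\iota$ such that $r(z)=\rho(\zeta+\iota z)$ has finite type. The conclusion of Lemma \ref{lem:open} for $r$ is a first-order statement, so it holds over $K$. By Step 1, it applies to $\widehat\rho\circ\iota'$ for every linear embedding $\iota'$ over $K(i)$ close enough to $\iota$. Take such an $\iota'$ transversal to $V$. Then $\widehat\rho\circ\iota'$ vanishes on a formal complex manifold of dimension $m-q+1\ge1$, and hence on a nonsingular formal curve. This contradicts Lemma \ref{lem:open}.
\end{proof}

\section{An Approximation Theorem}

We lift $S$ to $\C^{2n-1}$ by the map
\[
Z=(z_1,\ldots,z_n,\beta_1,\ldots,\beta_{n-1}).
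\]
Webster \cite{Web} observed that the lift is totally real where the Levi form is nondegenerate. At such points every smooth function is holomorphic in $Z$ to infinite order. We need a substitute at the other points.

\begin{defn}
An \emph{$N$-jet} is a family $a=(a_\gamma)_{|\gamma|\le N}$ of $C^1$ functions on an open subset of $S$, indexed by multi-indices with $2n-1$ entries. It is \emph{holomorphic} if
\[
da_\gamma=\sum_ja_{\gamma+e_j}\,dZ_j,\qquad |\gamma|<N.
\]
Its pointwise size at the scale $\ell>0$ is $|a|_\ell=\max_\gamma\ell^{|\gamma|}(|a_\gamma|+\ell|da_\gamma|)$.
\end{defn}

Jets are multiplied by the Leibniz rule. Then $|ab|_\ell\le C_N|a|_\ell|b|_\ell$, and holomorphic jets form an algebra. A polynomial $P$ on $\C^{2n-1}$ defines the holomorphic jet $((\partial^\gamma P)\circ Z)$, which we also denote by $P$.

\begin{thm}\label{thm:approx}
If $\zeta$ has finite $1$-type, there are a neighborhood $U\subset S$ of $\zeta$ and an integer $\kappa$ with the following property. Given an open set $U'\subset U$, a function $\varphi\in C_c^\infty(U')$ and $N\ge1$, there is for every small $\epsilon>0$ a holomorphic $N$-jet $a$, compactly supported in $U'$, with
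\[
|a_0-\varphi|\lesssim\epsilon,\qquad |a|_{\epsilon^\kappa}\lesssim1.
\]
The constants do not depend on $\epsilon$.
\end{thm}

A \emph{cutoff} for $B(x,r)$ is a holomorphic $N$-jet which equals $1$ on $B(x,r)$ and has compact support in $B(x,2r)$. Call a smooth germ $g$ at $\zeta$ \emph{admissible} if there are a neighborhood $U$ and an integer $\kappa\ge2$ such that the following holds for every $N$. Whenever $x\in U$ and
\[
0<r\le\min(|g(x)|,1/2)^\kappa,
\]
the ball $B(x,r)$ has a cutoff $\chi$ with $|\chi|_{r^\kappa}\le C_N$.

One may always increase $\kappa$. Consequently, if $g_1,\ldots,g_k$ are admissible and $|g|^m\le C\max|g_l|$, then $g$ is admissible. So the admissible germs form an ideal equal to its real radical.

\begin{lem}\label{lem:jacobian}
Let $g_1,\ldots,g_k$ be admissible, with $k\ge0$, and let $E$ be a set of $2n-1-k$ indices. Then the function $\Delta$ defined by
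\[
\bigwedge_{j\in E}dZ_j\wedge dg_1\wedge\cdots\wedge dg_k=\Delta\,dx
\]
is admissible.
\end{lem}

\begin{proof}
Write $g=(g_1,\ldots,g_k)$. Choose $U$ and $\kappa$ so that cutoffs exist as in the definition, with $|g|$ the Euclidean norm. Fix a large integer $\kappa'\ge3\kappa^2$. Let $x$ be near $\zeta$ and $0<r\le\min(|\Delta(x)|,1/2)^{\kappa'}$. Then $r$ is small, $B(x,3r)\subset U$, and $|\Delta|\ge r$ on this ball. Constants below may depend on $N$, but not on $x$ or $r$.

On $B(x,3r)$, let $V_j$ $(j\in E)$ and $W_l$ be the complex vector fields dual to the forms $dZ_j$ and $dg_l$. They commute, because these forms are closed. Put $V_j=0$ for $j\notin E$. Take a smooth function $\varphi$, equal to $1$ on $B(x,4r/3)$ and supported in $B(x,5r/3)$, whose derivatives of order $m$ are $O(r^{-m})$. The coefficients of our vector fields are smooth functions divided by $\Delta$. Hence a product of $m$ of them applied to $\varphi$ is $O(r^{-2m})$, and its differential is $O(r^{-2m-1})$. If $k=0$, the jet $(V^\gamma\varphi)$ is the required cutoff.

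Suppose $k\ge1$. Put $M=\kappa^2(N+1)+2$ and $\tau=\min(1,|g|/r^3)$. Let $\omega$ be a fixed smooth function of $|g|^2/r^6$ which is $1$ where $|g|\le r^3$ and $0$ where $|g|\ge2r^3$. For $|\gamma|\le N+M+1$, define
\[
b_\gamma=V^\gamma\varphi+\omega\sum_{1\le|\nu|\le M}\frac{(-g)^\nu}{\nu!}V^\gamma W^\nu\varphi.
\]
Then $|b|_{r^2}\lesssim1$. Where $|g|<r^3$, we have $V_jb_\gamma=b_{\gamma+e_j}$, and the sum for $W_lb_\gamma$ telescopes to its terms with $|\nu|=M$. Elsewhere $\tau=1$. In both cases,
\begin{equation}\label{eq:defect}
\Big|db_\gamma-\sum_jb_{\gamma+e_j}dZ_j\Big|\lesssim r^{-2|\gamma|-2}\tau^M,\qquad|\gamma|\le N+M.
\end{equation}
Thus $b$ is holomorphic at the points where $g=0$. We correct it at the other points by a construction of Whitney type.

The function $(r^3\tau)^\kappa$ has a small Lipschitz constant. We can therefore cover $B(x,2r)\cap\{g\ne0\}$ by balls $B(y_i,r_i)$, centered in this set, with
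\[
r_i=(r^3\tau_i)^\kappa,\qquad \tau_i=\tau(y_i),
\]
whose doubles have bounded overlap and are locally finite in $\{g\neq0\}$. On the $i$-th double, $\tau\approx\tau_i$. Each ball has a cutoff $\chi_i$ with $|\chi_i|_{r_i^\kappa}\lesssim1$. The holomorphic jets
\begin{equation}\label{eq:partition}
\psi_i=\chi_i\prod_{j<i}(1-\chi_j)
\end{equation}
sum to $1$ on the union of the balls. Bounded overlap gives $|\psi_i|_{r_i^\kappa}\lesssim1$. With $\ell=r^{3\kappa^2}$, it follows that
\begin{equation}\label{eq:psi}
|\psi_i|_\ell\lesssim\tau_i^{-\kappa^2(N+1)}.
\end{equation}

Let $P_i$ be the polynomial of degree at most $N+M$ whose derivatives at $Z(y_i)$ are the $b_\gamma(y_i)$, $|\gamma|\le N+M$. Put $f_\gamma=r^{2|\gamma|}((\partial^\gamma P_i)\circ Z-b_\gamma)$. On $B(y_i,2r_i)$, we have $f_\gamma=O(1)$ for $|\gamma|=N+M+1$. For smaller $|\gamma|$, we have $f_\gamma(y_i)=0$, and \eqref{eq:defect} gives
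\[
r^2|df_\gamma|\lesssim\sum_j|f_{\gamma+e_j}|+\tau_i^M.
\]
Since $r_i/r^2\le\tau_i$, integration along segments and downward induction on $|\gamma|$ show that $|f_\gamma|\lesssim\tau_i^M$ for $|\gamma|\le N+1$. As $N$-jets, therefore, $|P_i-b|_{\ell}\lesssim\tau_i^M$ on this ball. Together with \eqref{eq:psi}, this gives
\[
\Big|\sum_i\psi_i(P_i-b)\Big|_\ell\lesssim\tau^2.
\]
Hence this sum, extended by zero to $\{g=0\}$, is of class $C^1$, with zero differential on that set.

On $B(x,2r)$, put $\chi=b+\sum\psi_i(P_i-b)$. Where $g\ne0$, it equals the holomorphic jet $\sum\psi_iP_i$. Where $g=0$, it is holomorphic by \eqref{eq:defect}. Also $|\chi|_\ell\lesssim1$. Finally, if $\varphi$ is constant near $y_i$, then $P_i$ is that constant. Since $r_i\le r^6$, the jet $\chi$ equals $1$ on $B(x,r)$ and vanishes near the boundary of $B(x,2r)$. It is the required cutoff.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:approx}]
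The fields $\bar L_i$ span the annihilator of $dz_1,\ldots,dz_n$ in the complexified tangent bundle of $S$. So, for any functions $F_j$, the form $dz_1\wedge\cdots\wedge dz_n\wedge dF_1\wedge\cdots\wedge dF_{n-1}$ is a nonvanishing multiple of $\det(\bar L_iF_j)\,dx$. Moreover,
\[
\bar L_i\beta_j=\lambda_{ji}/\rho_n=\overline{\lambda_{ij}}/\rho_n,\qquad \bar L_i\bar g=\overline{L_ig}.
\]
Up to conjugation and a unit, every determinant formed from the rows \eqref{eq:rows} is therefore a function $\Delta$ as in Lemma \ref{lem:jacobian}. By induction, $I_k^1(\zeta)$ consists of admissible germs for every $k$. By Theorem \ref{thm:kohn}, the constant $1$ is admissible.

Cover the support of $\varphi$ by balls $B(y_i,\epsilon)$, centered in it, whose doubles have bounded overlap. Take cutoffs for these balls, and form $\psi_i$ as in \eqref{eq:partition}. Then $a=\sum\varphi(y_i)\psi_i$ has the stated properties.
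\end{proof}

\section{An Inequality}

From now on, $\Omega$ is a smoothly bounded pseudoconvex domain of finite type. Let $\II$ be the ideal sheaf generated by functions $h_1,\ldots,h_m$ holomorphic near $\overline\Omega$, not all zero on $\Omega$. Define
\[
[\II]=\overline{\textstyle\sum_jh_jL_a^2(\Omega)},\qquad \PP_\II=\{F\in L_a^2(\Omega):F_z\in\II_z\text{ for all }z\in\Omega\}.
\]
Ideals of holomorphic germs are closed under locally uniform convergence. So $\PP_\II$ is a submodule, and it contains $[\II]$. The aim of this section is the following estimate.

\begin{thm}\label{thm:ineq}
There is $\mu\ge1$, depending only on $\Omega$, with the following property. Suppose that $\varphi\in C^\infty(\overline\Omega)$ and that $\II_\zeta$ is principal for every $\zeta\in S\cap\operatorname{supp}\varphi$. Then there are $b,C>0$ such that, for all small $\epsilon>0$ and all $F\in\PP_\II$,
\begin{equation}\label{eq:main}
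\dist(\varphi F,[\II])\le C\epsilon\big(\|F\|+\|(\delta/\epsilon^\mu)^bF\|\big).
\end{equation}
\end{thm}

The idea is to regard a holomorphic jet as the symbol of an operator, with $\partial_j\partial_n^{-1}$ in place of $\beta_j$, as in the calculus of microdifferential operators \cite{SKK}. This operator is close to multiplication by $a_0$. Its values are so nearly holomorphic that the unweighted estimate of Lemma \ref{lem:dbar} can correct them.

Cover $S$ once and for all by finitely many sets $U$ from Theorem \ref{thm:approx}, each with its chart \eqref{eq:chart}. Let $\kappa$ be the largest of the exponents. Fix a point of one of these sets and translate it to the origin. Let $h\not\equiv0$ be holomorphic near $\overline\Omega$, and let $d$ be its order of vanishing at $0$.

Points of $\Omega$ near $0$ are written $z=x-se_n$, with $x=\pi(z)\in S$ and $s=|\rho(z)|\approx\delta(z)$. Lebesgue measure is $dx\,ds$. For a small fixed $c>0$, put
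\[
\Lambda_{x,t}(u)=x-te_n+ct\,u_ne_n+c\sqrt t\sum_{j<n}u_j\big(e_j-\beta_j(x)e_n\big),
\]
and let $E(x,t)$ be the image of the unit ball. It has volume comparable to $t^{n+1}$. By Taylor's formula, $t/2<|\rho|<2t$ on it when $t$ is small. Define
\[
G(x,t)^2=\frac1{|E(x,t)|}\int_{E(x,t)}|hf|^2,\qquad L_x^\alpha=\prod_{j<n}\big(\partial_j-\beta_j(x)\partial_n\big)^{\alpha_j}.
\]
The operator $L_x^\alpha$ has constant coefficients. The next lemma is our counterpart of the sub-mean inequality \cite[Theorem 3.1]{DGW}.

\begin{lem}\label{lem:submean}
For $x\in S$ near $0$, small $t>0$, $0\le s\le t$ and $f\in\Hol(E(x,t))$,
\[
\big(|h(x-se_n)|+t^d\big)\,|L_x^\alpha f(x-te_n)|\le C_\alpha t^{-|\alpha|/2}G(x,t).
\]
\end{lem}

\begin{proof}
Let $Q$ be the Taylor polynomial of degree $2d$ at the origin of $H=h\circ\Lambda_{x,t}$, and let $|Q|_*$ be its maximum modulus on $\{|u|\le1/c\}$. The linear part of $\Lambda_{x,t}$ has norm $O(\sqrt t)$, and its inverse has norm $O(1/t)$. The derivative of $h$ of order $d$ is bounded below near $0$. Hence
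\[
|Q|_*\gtrsim t^d,\qquad |H-Q|\lesssim t^{d+1/2}\quad\text{on }\{|u|\le1/c\}.
\]
So $H/|Q|_*$ is uniformly close to a compact set of nonzero polynomials.

For each polynomial in that set and each $|u|\le1/2$, there is a circle $\{u+e^{i\alpha}v:\alpha\in\R\}$, with $|v|\le1/4$, on which the polynomial has no zero. By compactness, such a circle can always be chosen so that $|H|\gtrsim|Q|_*$ on it. The maximum principle and the mean value inequality give
\[
|Q|_*\sup_{|u|\le1/2}|f\circ\Lambda_{x,t}|\lesssim\sup_{|u|\le3/4}|(hf)\circ\Lambda_{x,t}|\lesssim G(x,t).
\]
Now apply Cauchy's estimates in $u_1,\ldots,u_{n-1}$, and note that $x-se_n=\Lambda_{x,t}(u)$ for some $|u|\le1/c$.
\end{proof}

The same use of circles shows that, for a compact set $\Omega_0\subset\Omega$, the supremum of $|f|$ on $\Omega_0$ is controlled by the $L^2$ norm of $hf$ on any neighborhood of $\Omega_0$.

If $w\in E(x,t)$, then $|w-x|\lesssim\sqrt t$ and
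\[
\Big|w_n-x_n+\sum_{j<n}\beta_j(w)(w_j-x_j)\Big|\lesssim t.
\]
For fixed $w$ and $t$, this confines $x$ to a set of measure $O(t^n)$. Fubini's theorem and Hardy's inequality therefore give, for $b\ge0$,
\begin{equation}\label{eq:hardy}
\iint\Big(\int_s^{t_1}t^{b-1}G(x,t)\,dt\Big)^2ds\,dx\le4\iint t^{2b}G(x,t)^2\,dt\,dx\lesssim\int\delta^{2b}|hf|^2.
\end{equation}
Here $x$ ranges over a small open subset of $S$, the variables $s,t$ range over $(0,t_1)$, and the last integral is over the union of the ellipsoids involved.

For a small $r_0$, let $\Omega'=\{x-se_n:x\in B(0,r_0),\ 0<s<r_0\}$. Choose $t_1>0$ small, and then a still smaller ball $U'\subset S$ about $0$, so that $E(x,t)\subset\Omega'$ for $x\in U'$ and $t\le t_1$. For small $z'$, the slice of $\Omega'$ over $z'$ is simply connected and contains $-t_1$. For $f\in\Hol(\Omega')$ we may thus define
\[
D_jf(z)=\partial_j\int_{-t_1}^{z_n}f(z',w)\,dw,\qquad j<n.
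\]
These operators commute, preserve holomorphy, and satisfy $\partial_nD_j=\partial_j$.

Put $N=4d+1$. Let $a$ be a holomorphic $N$-jet with compact support in $U'$, and consider the polynomials
\[
a_x(X)=\sum_{|\gamma|\le N}a_\gamma(x)\,(X-Z(x))^\gamma/\gamma!,\qquad X\in\C^{2n-1}.
\]
Since $a$ is holomorphic, differentiation in $x$ leaves only the terms of top order:
\begin{equation}\label{eq:telescope}
d_xa_x(X)=\sum_{|\gamma|=N}da_\gamma(x)\,(X-Z(x))^\gamma/\gamma!.
\end{equation}
Fix a smooth function $\vartheta(s)$ which equals $1$ near $0$ and vanishes for $s\ge t_1/2$. Define
\[
T_af(z)=\vartheta(s)\,\big[a_x(z,D)f\big](z),\qquad z=x-se_n,
\]
where the powers of $z$ stand to the left of the powers of $D=(D_1,\ldots,D_{n-1})$. Extended by zero, $T_af$ is a $C^1$ function on $\Omega$.

\begin{lem}\label{lem:quant}
Suppose $|a|_\ell\le1$ for some $0<\ell\le1$. Then, for $f\in\Hol(\Omega')$,
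\begin{align}
\|hT_af-\vartheta\,(a_0\circ\pi)\,hf\|&\lesssim\sum_{k=1}^N\ell^{-k}\|\delta^{k/2}hf\|_{L^2(\Omega')},\label{eq:q1}\\
\|\bpartial T_af\|&\lesssim\ell^{-N-1}\|\delta^{d+1/2}hf\|_{L^2(\Omega')}.\label{eq:q2}
\end{align}
The constants do not depend on $a$, $\ell$ or $f$.
\end{lem}

\begin{proof}
For fixed $x$, put $f_\alpha=(D-\beta(x))^\alpha f$. Since $z-x=-se_n$, the function $T_af(z)$ is a sum of terms $s^jf_\alpha(z)$ with $k=j+|\alpha|\le N$ and coefficients $O(\ell^{-k})$. The term with $k=0$ is $\vartheta a_0(x)f(z)$.

We have $\partial_n^{|\alpha|}f_\alpha=L_x^\alpha f$. For $\alpha\neq0$, Taylor's formula at $x-t_1e_n$ gives
\begin{equation}\label{eq:taylor}
f_\alpha(x-se_n)=\int_s^{t_1}\frac{(t-s)^{|\alpha|-1}}{(|\alpha|-1)!}L_x^\alpha f(x-te_n)\,dt+O\Big(\sup_{\Omega_0}|f|\Big),
\end{equation}
where $\Omega_0$ is a fixed compact subset of $\Omega'$. The error is dominated by $\|\delta^bhf\|_{L^2(\Omega')}$ for any fixed $b$. Apart from this error, Lemma \ref{lem:submean} gives
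\[
|h(z)|s^j|f_\alpha(z)|\lesssim\int_s^{t_1}t^{k/2-1}G(x,t)\,dt,\qquad
s^j|f_\alpha(z)|\lesssim\int_s^{t_1}t^{k/2-d-1}G(x,t)\,dt.
\]
For $\alpha=0$, we use instead $|h|s^k|f|\le s^{k/2}|hf|$ and $s^k|f(z)|\lesssim s^{k/2-d}G(x,s)$. The first estimate in each pair, together with \eqref{eq:hardy}, proves \eqref{eq:q1}.

For fixed $x$, the function $a_x(z,D)f$ is holomorphic in $z$. So $\bpartial$ acts only on $\vartheta$ and on $x=\pi(z)$. The contribution of $\vartheta$ is $O(\ell^{-N}\sup_{\Omega_0}|f|)$, after enlarging $\Omega_0$. By \eqref{eq:telescope}, the contribution of $x$ consists of terms $s^jf_\alpha$ with $k=N$ and coefficients $O(\ell^{-N-1})$. Since $N/2-d=d+1/2$, the second estimate in each pair and \eqref{eq:hardy} prove \eqref{eq:q2}.
\end{proof}

If $hf\in L^2(\Omega')$, we can now define a holomorphic function on all of $\Omega$ by
\[
\widetilde T_af=T_af-\Theta\bpartial T_af.
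\]

\begin{lem}\label{lem:member}
Let $W$ be a neighborhood of $0$, and suppose that $r_0$ was chosen small enough in terms of $W$. If $f\in\Hol(\Omega\cap W)$ and $hf\in L^2(\Omega\cap W)$, then $h\widetilde T_af\in[h]$.
\end{lem}

\begin{proof}
For $0<\eta<r_0$, the translate $f^\eta(z)=f(z-\eta e_n)$ is holomorphic near $\overline{\Omega'}$. Hence $T_af^\eta$ is bounded, $\widetilde T_af^\eta\in L_a^2(\Omega)$, and $h\widetilde T_af^\eta\in[h]$.

Lemma \ref{lem:submean} gives $|hf^\eta|(x-se_n)\lesssim G(x,s+\eta)$. By \eqref{eq:hardy}, the functions $hf^\eta$ are bounded in $L^2(\Omega')$. By Lemma \ref{lem:quant}, $hT_af^\eta$ and $\bpartial T_af^\eta$ are bounded in $L^2(\Omega)$. As $\eta\to0$ they converge pointwise, and hence weakly, to $hT_af$ and $\bpartial T_af$. The subspace $[h]$ is weakly closed, so the conclusion follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:ineq}]
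Let $\zeta\in S\cap\operatorname{supp}\varphi$. By Nakayama's lemma, one of the generators, say $h$, generates $\II$ on a neighborhood $W$ of $\zeta$. On $\Omega\cap W$, every $F\in\PP_\II$ has the form $hf$ with $f$ holomorphic. Carry out the above construction at $\zeta$.

Finitely many of the resulting sets $U'_i$ cover $S\cap\operatorname{supp}\varphi$. Write $\varphi|_S=\sum\varphi_i$ with $\varphi_i\in C_c^\infty(U_i')$. Then
\[
\varphi-\sum_i\vartheta_i\,(\varphi_i\circ\pi_i)=O(\delta).
\]
For each $i$, take the jet $a$ that Theorem \ref{thm:approx} associates with $\varphi_i$ and $\epsilon$. Put $\ell=\epsilon^\kappa$ and $w=\delta^{1/4}/\ell$. We have $h\widetilde T_af\in[\II]$ by Lemma \ref{lem:member}. Since $d+1/2=(N+1)/4$, Lemma \ref{lem:quant} and the boundedness of $h$ and $\Theta$ give
\[
\|\vartheta_i\,(\varphi_i\circ\pi_i)F-h\widetilde T_af\|\lesssim\epsilon\|F\|+\sum_{k=1}^{N+1}\|w^kF\|.
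\]
Let $4b$ be the largest of the numbers $N+1$ that occur. Then $\delta\lesssim w$, and $w^k\le\epsilon(1+(w/\epsilon)^{4b})$ for $1\le k\le4b$. Summing over $i$ proves \eqref{eq:main} with $\mu=4\kappa+4$.
\end{proof}

\section{Main Result}

We can now prove Theorem \ref{thm:A}, in a slightly stronger form. Put $p_0=(2n+1)\mu/2$.

\begin{thm}\label{thm:main}
Suppose that $\II_\zeta$ is principal for every $\zeta\in\partial\Omega$. Let $\MM$ be a submodule with $[\II]\subset\MM\subset\PP_\II$. Then $\MM$ and $L_a^2(\Omega)\ominus\MM$ are $p$-essentially normal for all $p>p_0$. In particular, this holds for $\MM=[h]$.
\end{thm}

One counting lemma remains.

\begin{lem}\label{lem:count}
Fix $b>0$. For every small $\eta>0$, there is a closed subspace of $L^2_a(\Omega)$ of codimension $O(\eta^{-2n-1})$ on which $\|(\delta/\eta)^bF\|\le2\|F\|$.
\end{lem}

\begin{proof}
Cover $\{\delta\ge\eta\}$ by $O(\eta^{-2n})$ Euclidean balls of radius $\eta/2$ centered in this set. Their doubles lie in $\Omega$. If $F$ vanishes to order $k$ at a center, its $L^2$ norm on that ball is at most $2^{-k}\|F\|$, by orthogonality of homogeneous polynomials. Impose this condition at every center, with $k$ a large multiple of $\log(1/\eta)$. Then $\{\delta\ge\eta\}$ contributes at most $\|F\|$ to the norm in question, and so does its complement. The number of conditions is $O(\eta^{-2n}k^n)$.
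\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Let $P_\MM$ be the projection of $L^2(\Omega)$ onto $\MM$, and put
\[
H_j=(1-P_\MM)M_{\bar z_j}P_\MM.
\]
Apply Theorem \ref{thm:ineq} with $\varphi=\bar z_j$, and Lemma \ref{lem:count} with $\eta=\epsilon^\mu$. We find that $H_j$ has norm $O(\epsilon)$ on a subspace of $\MM$ of codimension $O(\epsilon^{-2p_0})$. Its $k$-th singular value is therefore $O(k^{-1/(2p_0)})$, and $H_j\in\mathcal S^{2p}$ for $p>p_0$.

Since $\MM$ is invariant, $[P_\MM,M_{z_j}]=H_j^*\in\mathcal S^{2p}$. The case $h=1$ gives the same conclusion for the Bergman projection $P$. So $[E,M_{z_j}]\in\mathcal S^{2p}$ both for $E=P_\MM$ and for $E=P-P_\MM$. In either case,
\[
[EM_{z_i}E,EM_{\bar z_j}E]=EM_{\bar z_j}(1-E)M_{z_i}E-EM_{z_i}(1-E)M_{\bar z_j}E,
\]
which lies in $\mathcal S^p$ by H\"older's inequality for Schatten classes.
\end{proof}

\section{The Geometric Arveson--Douglas Conjecture}

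The geometric form of the conjecture concerns the modules $\PP_V$. In \cite{DGW}, the case of a hypersurface $V$ in the ball was reduced to that of a principal submodule by solving a Cousin problem and then proving a density theorem. Theorem \ref{thm:main} needs only local defining functions, so no topological hypothesis is required here. The density theorem also remains true.

\begin{thm}\label{thm:geom}
Let $\Omega$ be a smoothly bounded pseudoconvex domain of finite type.
\begin{enumerate}
\item If $V$ is an analytic set of pure codimension one in a neighborhood of $\overline\Omega$, then $\PP_V$ and $\PP_V^\perp$ are $p$-essentially normal for all $p>p_0$.
\item If $h$ is holomorphic near $\overline\Omega$, then $[h]=L_a^2(\Omega)\cap h\Hol(\Omega)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The ideal sheaf $\II$ of $V$ is coherent and locally principal. By Lemma \ref{lem:dbar}(2) and Cartan's Theorem A, it has finitely many generators near $\overline\Omega$. Since $\PP_V=\PP_\II$, Theorem \ref{thm:main} applies.

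(2) We may assume that $h\not\equiv0$. The right side is $\PP_{(h)}$, which contains $[h]$. Conversely, let $f\in\Hol(\Omega)$ with $hf\in L^2(\Omega)$. Let $\Sigma(f)$ be the set of boundary points near which $f$ is not square integrable.

We saw in Section 4 that $1$ is admissible. Hence $S$ is covered by finitely many balls $B_i$, each having a cutoff $\chi_i$ to which the construction of Section 5 applies. Put $f_1=f-\widetilde T_{\chi_1}f$. By Lemma \ref{lem:member}, $hf-hf_1\in[h]$.

Near every point of $B_1$ we have $T_{\chi_1}f=f$, so $f_1$ is square integrable there. Also, if $f$ is square integrable near a boundary point, so is $T_{\chi_1}f$. To see this, split the integral in \eqref{eq:taylor} at a small $t_2$. The part with $t\ge t_2$ is bounded. The part with $t\le t_2$ involves $f$ only near the given point, and it is estimated by Lemma \ref{lem:submean} and \eqref{eq:hardy} with $1$ in place of $h$. Thus $\Sigma(f_1)\subset\Sigma(f)\setminus B_1$.

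Repeating this with the other balls, we arrive at a holomorphic function $f_k$ with $hf-hf_k\in[h]$ and $\Sigma(f_k)=\emptyset$. Then $f_k\in L_a^2(\Omega)$, and $hf\in[h]$.
\end{proof}

We close with three remarks.

\begin{rem}
If $\Omega$ is strongly pseudoconvex, every smooth function $\varphi$ supported in a chart is the component $a_0$ of the holomorphic jet $(V^\gamma\varphi)$, and no approximation is needed. Lemma \ref{lem:quant} then gives $\dist(\bar z_jF,[h])\lesssim\|\delta^{1/2}F\|$. With \cite[Lemma 4.4]{DGW}, this recovers the range $p>n$.
\end{rem}

\begin{rem}
If $n=2$, every $\II$ is principal outside a discrete set, and $\PP_\II$ is essentially normal with no further hypothesis. Indeed, subtract from $\bar z_j$ a holomorphic polynomial agreeing with it at the finitely many exceptional boundary points. The difference is a uniform limit of functions $\varphi$ allowed in Theorem \ref{thm:ineq}. By Lemma \ref{lem:count}, $H_j$ is compact. For $n\ge3$, we have not settled the case of arbitrary ideals.
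\end{rem}

\begin{rem}
The proof of Theorem \ref{thm:kohn} is by contradiction. It gives no bound for the number of steps or for the orders of the radicals. Accordingly, we have no explicit value for $p_0$, and we do not know whether $[h]$ is always $p$-essentially normal for exactly the same $p$ as $L_a^2(\Omega)$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{Arv} W. Arveson, $p$-summable commutators in dimension $d$, J. Operator Theory 54 (2005).
\bibitem{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton University Press, 1999.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{BD} C. Bruce and A. Dor-On, A proof of the Arveson--Douglas conjecture, arXiv:2611.37464.
\bibitem{Cat84} D. Catlin, Global regularity of the $\bpartial$-Neumann problem, Proc. Sympos. Pure Math. 41 (1984).
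\bibitem{Cat87} D. Catlin, Subelliptic estimates for the $\bpartial$-Neumann problem on pseudoconvex domains, Ann. of Math. 126 (1987).
\bibitem{DA} J. P. D'Angelo, Real hypersurfaces, orders of contact, and applications, Ann. of Math. 115 (1982).
\bibitem{DF} K. Diederich and J. E. Forn\ae ss, Pseudoconvex domains with real-analytic boundary, Ann. of Math. 107 (1978).
\bibitem{DFT1} L. Ding, X. Fang and X. Tang, The homogeneous Arveson--Douglas theorem, arXiv:2611.41335.
\bibitem{DFT2} L. Ding, X. Fang and X. Tang, Essential normality and Schatten estimates for polynomial submodules of the Drury--Arveson shift, arXiv:2612.05981.
\bibitem{Dou} R. G. Douglas, A new kind of index theorem, in \emph{Analysis, Geometry and Topology of Elliptic Operators}, World Scientific, 2006.
\bibitem{DGW} R. G. Douglas, K. Guo and Y. Wang, On the $p$-essential normality of principal submodules of the Bergman module on strongly pseudoconvex domains, arXiv:1708.04949.
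\bibitem{DW} R. G. Douglas and K. Wang, A harmonic analysis approach to essential normality of principal submodules, J. Funct. Anal. 261 (2011).
\bibitem{Du} Y.-H. Du, Failure of bounded $\bpartial$-solvability on pseudoconvex domains of finite type, arXiv:2611.03127.
\bibitem{EP} A. J. Engler and A. Prestel, \emph{Valued Fields}, Springer, 2005.
\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bpartial$ operator, Acta Math. 113 (1965).
\bibitem{Kohn} J. J. Kohn, Subellipticity of the $\bpartial$-Neumann problem on pseudo-convex domains: sufficient conditions, Acta Math. 142 (1979).
\bibitem{Nic} A. C. Nicoara, The Kohn algorithm on Denjoy--Carleman classes, preprint.
\bibitem{Peak} \emph{Peak functions on finite type domains}, preprint, arXiv:2612.25534.
\bibitem{SKK} M. Sato, T. Kawai and M. Kashiwara, Microfunctions and pseudo-differential equations, Lecture Notes in Math. 287, Springer, 1973.
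\bibitem{Sib} N. Sibony, Une classe de domaines pseudoconvexes, Duke Math. J. 55 (1987).
\bibitem{Siu} Y.-T. Siu, Effective termination of Kohn's algorithm for subelliptic multipliers, Pure Appl. Math. Q. 6 (2010).
\bibitem{Str} E. J. Straube, \emph{Lectures on the $L^2$-Sobolev Theory of the $\bpartial$-Neumann Problem}, European Mathematical Society, 2010.
\bibitem{Web} S. M. Webster, On the reflection principle in several complex variables, Proc. Amer. Math. Soc. 71 (1978).
\bibitem{Zai} D. Zaitsev, Tower multitype and global regularity of the $\bpartial$-Neumann operator, preprint, 2024.
\end{thebibliography}
\end{document}
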